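# The periodic inverse spectral problem for Euler–Bernoulli beams and disconjugate operators of any order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the periodic inverse spectral problem for the operators $(\partial-v_n)\cdots(\partial-v_1)$ with real $v_j\in L^2$. The order $n$ is arbitrary, and there is no smallness, genericity or finite-gap assumption. The spectral data give a norm-preserving homeomorphism onto $\ell^2$. We characterize the spectra, show that isospectral sets are tori, and prove that finite-gap operators are dense. The same results hold for periodic Euler–Bernoulli beams. We also prove that the corresponding Dubrovin system is uniquely solvable, and we give trace formulas that recover both coefficients of $\partial^4+2\partial p\partial+q$.

## 1. Introduction and results

### 1.1. Previous work

For Hill's operator the periodic inverse problem is completely solved. Spectra are parametrized by conformal slit maps [MO], isospectral sets are tori [MT], and the potential is recovered from Dubrovin's equations and a trace formula [Du, Tr]. For coefficients of the regularity used here, see [Ko].

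Badanin and Korotyaev [BK2] proved trace formulas for $\partial^4+2\partial p\partial+q$ and posed the extension of the Dubrovin scheme to fourth order as an open problem. Their formula recovers one combination of $p$ and $q$, and the eigenvalues in it may collide.

To my knowledge, the best previous results for order $n\ge3$ are the following.

* Krichever [Kr] constructed the operators whose spectral curve has finite genus.
* For $n=3$, McKean [Mc] and Badanin–Korotyaev [BK3, BK4] treated the periodic inverse problem for *small* coefficients. Bondarenko [Bo] proved global uniqueness and sufficient conditions for existence in a different third-order problem, with two boundary spectra as data.
* For periodic beams, Papanicolaou [P1, P2] developed the direct theory of gaps, pseudogaps and multipoint eigenvalues. He proved that a beam operator without pseudogaps is the square of a second-order operator.
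* Kenyon and Okounkov [KO] solved the finite-dimensional analogue, for periodic dimer models.

I know of no previous global parametrization of the spectra or isospectral sets of periodic beams, or of the operators below for any $n\ge3$.

The idea of using the areas of ovals as coordinates comes from [KO], and the Monge–Ampère equation of Section 2 comes from [MR, KOS]. As in [Mc] and [P1], the auxiliary spectrum is a multipoint spectrum. It replaces the eigenvalues of [BK2] and removes the collisions.

### 1.2. The operators

Let $n\ge2$, $\mathbb T=\mathbb R/\mathbb Z$, and $c\in\mathbb R^n$ with $\sum c_j=0$. Put
$$\mathcal V_c=\Big\{v\in L^2(\mathbb T;\mathbb R^n):\ \sum_j v_j=0,\ \int_0^1v=c\Big\},\qquad L_v=(\partial-v_n)\cdots(\partial-v_1).$$
With $v_{j+n}=v_j$, the equation $L_vy_1=\lambda y_1$ means
$$y_j'=v_jy_j+y_{j+1},\qquad y_{j+n}=\lambda y_j.\tag{1}$$
Let $M(\lambda)$ be the monodromy matrix for $(y_1,\dots,y_n)$. A *Floquet solution* is a nonzero solution with $y(x+1)=\rho y(x)$.

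Among smooth real periodic operators $\partial^n+u_2\partial^{n-2}+\cdots+u_n$, the $L_v$ are those that are disconjugate on $\mathbb R$. This is Pólya's factorization along the shift-invariant flag of principal solutions [Co, Ch. 3]. We do not treat other operators, which can have non-real branch points [BK1].

Put $v_j^\dagger=-v_{n+1-j}$, so that $L_v^*=(-1)^nL_{v^\dagger}$. Consider a periodic beam $(\mathsf a u_{\xi\xi})_{\xi\xi}=\lambda \mathsf b u$ with $\log\mathsf a,\log\mathsf b\in H^1$. Use the variable $x=\int(\mathsf b/\mathsf a)^{1/4}d\xi$, with period normalized to $1$. Then $y_1=(\mathsf{ab}^3)^{1/8}u$ solves (1) with
$$v=(v_1,v_2,-v_2,-v_1),\qquad v_1=\tfrac18(\log \mathsf{ab}^3)',\qquad v_2=\tfrac18(\log\mathsf a^3\mathsf b)'.$$
So beams, up to constant factors, are exactly the case $n=4$, $c=0$, $v=v^\dagger$.

### 1.3. Slit maps

Write $z=e^{X+is}$ and $s_k=\pi k/n$. The rays $\Lambda_k=\{s=s_k\}$, $1\le k<n$, cut the upper half-plane $\mathbb C_+$ into sectors $S_1,\dots,S_n$.

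Call a radius $R$ *$\epsilon$-good* if $|\sin(R\sin s_k)|\ge\epsilon$ for $1\le k<n$. Fix a small $\epsilon_0$ and $\epsilon_0$-good radii $R_N\in[N,N+1]$. The phrase **at infinity** means uniformly on the circles $|z|=R_N$ as $N\to\infty$.

A *slit domain* $\Omega$ is $\mathbb C_+$ minus disjoint nondegenerate segments of the rays $\Lambda_k$, finitely many in each bounded set. A slit is *attached* if it starts at $0$, and *free* otherwise.

Let $\Gamma$ be the Schottky double of $\Omega$, with its second half identified with the mirror image of $\Omega$. The function $\lambda=z^n$ is holomorphic on $\Gamma$. The two shores of a free slit form an *oval*. The rest of $\partial\Omega$ is a line $O_0$, whose points over $\lambda=0$ are called *corners*. A function or differential on $\Gamma$ is *real* if it is real along $\partial\Omega$.

A **slit map** is a holomorphic function $\theta=Y+it$ on a slit domain, extending continuously to each closed sector, such that:

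1. $t=0$ on $O_0$, and $t$ equals a constant $t_\gamma$ on the oval of each free slit $\gamma$;
2. $\operatorname{Im}z\theta'(z)>0$ in $\Omega$;
3. $\theta(z)-z\to0$ at infinity.

We set $\theta(\bar z)=\overline{\theta(z)}$. Subscripts $\pm$ denote limits on $\Lambda_k$ as $s\to s_k\pm0$. Put
$$\delta=Y_--Y_+,\qquad I_\gamma=\int_\gamma\delta\,d\log|\lambda|.$$
Thus $I_\gamma$ is the area enclosed by the oval in the plane $(\log|\lambda|,Y)$.

### 1.4. Results

**Theorem 1 (direct problem).** *For every $v\in\mathcal V_c$ there is a slit map $\theta$, the quasimomentum, such that for non-real $\lambda$ the eigenvalues of $M(\lambda)$ are $e^{\theta(z)}$, $z^n=\lambda$. It is determined by $\det(\rho-M(\lambda))$. Its free slits are the nondegenerate segments among the gaps*
$$\gamma_a=\{z\in\Lambda_k:\ t(z)=\pi l\},\qquad a=(k,l),\quad 1\le k<n,\quad l\ge1.$$
*Each oval $O_a$ contains exactly one point $P_a$ at which the Floquet solution satisfies $y_1(0)=0$.*

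We call $D=\sum P_a$ the *divisor* of $v$. The numbers $\lambda(P_a)$ are eigenvalues of the multipoint problem $y_1(0)=y_1(1)=\dots=y_1(n-1)=0$.

If $\gamma_a=e^{is_k}[r^-,r^+]$, define the angle $\varphi_a$ by requiring that $P_a$ lie on the shore $\operatorname{sign}\sin\varphi_a$, at
$$|z|=\tfrac12(r^++r^-)+\tfrac12(r^+-r^-)\cos\varphi_a.$$
Write $I_a=I_{\gamma_a}$ and set
$$\beta_a(v)=\sqrt{2lI_a}\;e^{i\varphi_a},$$
with $I_a=\beta_a=0$ if the gap is *closed*, that is, a single point.

**Theorem 2 (main theorem).** *For every $n$ and $c$, the map $\beta$ is a homeomorphism of $\mathcal V_c$ onto $\ell^2(\{1,\dots,n-1\}\times\mathbb N;\mathbb C)$, and*
$$\|v-c\|_{L^2}^2=2\sum_{k,l}l\,I_{k,l}=\|\beta(v)\|^2_{\ell^2}.\tag{2}$$

**Corollary 3.**

* *(a) A slit map is a quasimomentum if and only if all $t_\gamma\in\pi\mathbb N$ and $\sum t_\gamma I_\gamma<\infty$.*
* *(b) The potentials in $\mathcal V_c$ with the same $\det(\rho-M(\lambda))$ as $v$ form a compact torus. The divisor maps it homeomorphically onto $\prod O_a$.*
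* *(c) Potentials with finitely many open gaps are real-analytic and dense in $\mathcal V_c$.*
* *(d) All gaps are closed if and only if $v$ is constant.*

**Theorem 4 (symmetric operators and beams).** *Let $c=c^\dagger$. Then $v\mapsto(\beta_{k,l})_{k\le n/2,\ l\ge1}$ is a homeomorphism of $\{v\in\mathcal V_c:v=v^\dagger\}$ onto $\ell^2$.*

For beams, the $\gamma_{2,l}$ give the spectral gaps and the $\gamma_{1,l}$ give the pseudogaps. Their areas can be prescribed arbitrarily, subject to $\sum l(I_{1,l}+I_{2,l})<\infty$. The beams with given areas form a torus, with one circle for each open gap and each open pseudogap.

Let $Q_1$ be the corner at which $\theta=c_1$; it exists by §3.4.

**Theorem 5 (Dubrovin equations and trace formulas).** *Let $\Gamma$ be the surface of $v\in\mathcal V_c$.*

*(a) For every $D\in\prod O_a$ there is a unique real meromorphic function $\mathfrak m_D$ on $\Gamma$ whose only poles are simple poles at $D$, with $\mathfrak m_D(Q_1)=0$ and $\mathfrak m_D/z\to1$ at infinity.*

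*(b) The divisor $D(\tau)$ of $v(\cdot+\tau)$ satisfies, in any real local coordinate $u$,*
$$\frac{d}{d\tau}u(P_a)=-\operatorname*{Res}_{P_a}\ \mathfrak m_{D}\,du\qquad\text{for all }a.\tag{3}$$
*It is the only solution with $C^1$ components and initial value $D(0)$. The point $P_{k,l}$ moves monotonically and makes $l$ turns per period.*

*(c) Let $n=4$ and let $v=v^\dagger$ be smooth, so that $L_v=\partial^4+2\partial p\partial+q$. Put $\mu_a=\lambda(P_a)$, $\varkappa_a=\log|\rho(P_a)|$ and $p_0=\int_0^1p$. Then*
$$p(\tau)=p_0+2\sum_a\dot\varkappa_a(\tau),\qquad \Big(p^2+\tfrac54p''-\tfrac32q\Big)'(\tau)=\sum_a\dot\mu_a(\tau),\tag{4}$$
*where the sums are over the ovals in $|z|<R_N$, with $N\to\infty$. At infinity,*
$$\theta(z)=z-\frac{p_0}{2z}+\frac1{8z^3}\int_0^1(p^2-2q)+O(z^{-4}).$$

Thus the spectrum and $D(0)$ determine $D(\tau)$ through (3), and then both $p$ and $q$ through (4). This carries out the scheme asked for in [BK2] for all smooth self-adjoint disconjugate fourth-order operators.

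## 2. The areas determine the slit map

Let $\theta$ be a slit map. By reflection, $d\theta$ is a real holomorphic differential on $\Gamma$. The Cauchy–Riemann equations read $Y_X=t_s$ and $Y_s=-t_X$.

The harmonic function $t_X=\operatorname{Im}z\theta'$ is positive in $\Omega$ and vanishes inside each slit. By Hopf's lemma, $Y_+$ is strictly convex and $Y_-$ is strictly concave in $X$ there. So $\delta$ is bounded and strictly concave on each slit, and it vanishes at the tips (the nonzero endpoints). Hence **$\delta>0$ inside each slit, and $Y$ is strictly decreasing in $s$.**

Let $c^{(k)}\in\mathbb R$ be the limit of $\theta$ at $0$ in $S_k$. By the same concavity, $c^{(k)}\ge c^{(k+1)}$, with strict inequality exactly when $\Lambda_k$ carries an attached slit.

Let $C(s)$ be continuous, with $C(0)=0$ and slope $c^{(k)}$ on $(s_{k-1},s_k)$. Define
$$U(X,s)=C(s)+\int_{-\infty}^Xt(X',s)\,dX'.$$
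The integral converges because $\theta$ is holomorphic on $\Gamma$ at the corners. The function $U$ is continuous, and $dU=t\,dX+Y\,ds$ in $\Omega$.

Integration along $|z|=R_N$ gives $U=\operatorname{Im}z+o(1)$ there. Between consecutive circles, $t-\operatorname{Im}z$ is bounded by monotonicity, and $X$ varies by $O(1/N)$. Therefore
$$U-\operatorname{Im}z\to0\quad\text{uniformly as }|z|\to\infty.\tag{5}$$
Taking $s=\pi$ gives $\sum c^{(k)}=0$.

**Proposition 6.** *A slit map, together with its domain, is determined by the numbers $c^{(k)}$ and the triples $(k,t_\gamma,I_\gamma)$ of its free slits $\gamma\subset\Lambda_k$.*

*Proof.* On $\Pi=(0,\pi)\times(0,\infty)$ define the continuous function
$$\sigma(s,T)=\max_X\,\big(TX-U(X,s)\big).$$
The maximum is attained where $t(X,s)=T$. The map $z\mapsto(s,t)$ is a diffeomorphism of $\Omega$ onto $\Pi$ minus the discrete set of points $p_\gamma=(s_k,t_\gamma)$. Off these points,
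$$\nabla\sigma=(-Y,X),\qquad \sigma_{TT}=1/t_X>0,\qquad \det D^2\sigma=1.$$
The last identity is $-dY\wedge dX=ds\wedge dt$.

So $\sigma$ is convex on every segment missing the $p_\gamma$, and by continuity on $\Pi$. Its subdifferential at $p_\gamma$ is the convex hull of the limiting gradients. This is the region bounded by the convex curve $(-Y_\pm(X),X)$, of area $I_\gamma/n$. Hence the Monge–Ampère measure of $\sigma$ is Lebesgue measure plus a mass $I_\gamma/n$ at each $p_\gamma$.

Let $\tilde\theta$ have the same data. We claim that $\sigma-\tilde\sigma\to0$ as $(s,T)$ leaves the compact subsets of $\Pi$.

* If $T\to0$ and $s\to s_*\in(0,\pi)$, both functions tend to $-C(s_*)$.
* If $s\to0$, $s\to\pi$ or $T\to\infty$, both maximizers leave the compact subsets of $\mathbb C_+$. There $U-\tilde U\to0$, by (5) and the definition of $U$. Also $|\sigma-\tilde\sigma|$ is at most the larger of the values of $|U-\tilde U|$ at the two maximizers.

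By Aleksandrov's comparison principle [Gu, Ch. 1], if two continuous convex functions on a closed rectangle have the same Monge–Ampère measure, then their difference attains its extreme values on the boundary. Exhausting $\Pi$ by rectangles gives $\sigma=\tilde\sigma$. Finally, $\nabla\sigma$ determines $\Omega$ and $\theta$. ∎

## 3. The direct problem

The substitution $y_j\mapsto e^{-\int_0^xv_j}y_j$ shows that weak convergence of $v$ in $L^2$ implies convergence of the fundamental matrix of (1), locally uniformly in $(x,\lambda)$. Note also that $M(0)$ is triangular with diagonal $(e^{c_j})$.

### 3.1. A sign lemma

The proof is a Budan–Fourier count.

**Lemma 7.** *Let $y$ be a Floquet solution with $\lambda\neq0$, and let $f=\operatorname{Re}y\not\equiv0$. If $f_j(x)=0$, then $f_{j-1}(x)f_{j+1}(x)<0$.*

*Proof.* We have $f_j'=v_jf_j+f_{j+1}$ and $f_{j+2n}=2\operatorname{Re}\lambda\,f_{j+n}-|\lambda|^2f_j$. So any $2n$ consecutive components form a nonzero solution of a periodic linear system, and they cannot all have zeros in one sufficiently short interval. By Rolle's theorem, the number of zeros of $f_j$ in a unit interval is bounded, uniformly in $j$ and in the interval.

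A *block* is a triple $(x_0,i,i')$ with $i'\ge i+2$, $f_i(x_0)f_{i'}(x_0)\ne0$, and $f_j(x_0)=0$ for $i<j<i'$. For these $j$ and for $x$ near $x_0$, the sign of $f_j(x)$ is that of $(x-x_0)^{i'-j}f_{i'}(x_0)$.

As $x$ increases through $x_0$, the number of sign changes in $f_i,\dots,f_{i'}$ stays the same if $i'=i+2$ and $f_if_{i'}<0$. In every other case it drops, and we call the block *bad*. We must show that there are no bad blocks.

The number of sign changes in $f_0,\dots,f_{nJ}$ is at most $nJ$. It can increase only at zeros of $f_0$ or $f_{nJ}$, and then by a bounded amount. So the box $0\le x\le J$, $0\le j\le nJ$ contains $O(J)$ bad blocks.

Suppose that $f$ has a bad block. The drop persists for $\operatorname{Re}(\kappa y)$ when $\kappa$ is near $1$, so each such solution has a bad block nearby. The translate $f_{j+n\mu}(x+\nu)$ is a positive multiple of $\operatorname{Re}(\kappa y_j(x))$ with $\kappa=\lambda^\mu\rho^\nu/|\lambda^\mu\rho^\nu|$. This $\kappa$ is near $1$ for a positive proportion of the pairs $(\mu,\nu)\in\mathbb N^2$. So the box contains at least $\epsilon J^2$ bad blocks, a contradiction. ∎

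### 3.2. The quasimomentum

Call a Floquet solution *non-real* if $(\lambda,\rho)\notin\mathbb R^2$. Lemma 7 then applies to all its nonzero multiples. It follows that no $y_j$ vanishes, and that all the ratios
$$m_j(x)=y_{j+1}(x)/y_j(x)$$
lie in the same open half-plane, $\mathbb C_+$ or $\mathbb C_-$. In particular the eigenspace of $\rho$ is one-dimensional. Using principal logarithms, define
$$z=\exp\Big(\frac1n\sum_{j=1}^n\operatorname{Log}m_j(x)\Big),\qquad\theta=\int_0^1(v_j+m_j)\,dx.\tag{6}$$
The *label* $z$ is an $n$-th root of $\lambda$, so it does not depend on $x$. It lies in the same half-plane as the $m_j$. We have $e^\theta=\rho$, and $\theta$ does not depend on $j$ because $\operatorname{Log}m_j$ is periodic.

Since the eigenspaces are one-dimensional, labels vary continuously. For fixed non-real $\lambda$, the total algebraic multiplicity of the eigenvalues with a given label is therefore constant along the homotopy $\kappa v$, $0\le\kappa\le1$. For $v=0$ the solutions $y_j=z^je^{zx}$ form a basis, so this multiplicity is $1$.

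Thus each root $z$ of $\lambda$ labels exactly one eigenvalue, and that eigenvalue is simple. This defines holomorphic functions $\theta(z)$ and $m_j(x,z)$ for $z^n\notin\mathbb R$.

Let $y^*$ be the solution with multiplier $1/\rho$ of the adjoint system
$$-(y_j^{*})'=v_jy_j^*+y_{j-1}^*,\qquad y^*_{j-n}=\lambda y_j^*.$$
Then $(-1)^jy^*_{n+1-j}$ is a Floquet solution for $v^\dagger$ and $(-1)^n\lambda$. By the same homotopy its label is $-z$, and
$$\theta_{v^\dagger}(-z)=-\theta_v(z).\tag{7}$$
In particular $m_j^*=y^*_{j-1}/y^*_j$ lies in the same half-plane as $z$.

Put $g_j=y_j^*y_j$ and $h_j=y_j^*y_{j+1}$. They are periodic in $x$ and $j$, and $g_j'=h_j-h_{j-1}$. So $G=\sum_{j=1}^ng_j$ and $H=\int_0^1h_j$ are constants. Differentiating (1) in $\lambda$ and pairing with $y^*$ gives
$$\lambda\,d\theta/d\lambda=H/G.\tag{8}$$

The next step adapts the Coulomb gauge of [KLRR]. Choose $T_j(x)$ with $T_j'=h_j$ and $T_j-T_{j-1}=g_j$, and interpolate linearly in $j$. The resulting map $\mathbb R^2\to\mathbb C$ is $Hx+Gj/n$ plus a periodic map. Integrating its Jacobian over a period cell gives, for $z\in\mathbb C_+$,
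$$\operatorname{Im}(\bar GH)=\frac12\sum_{j=1}^n\int_0^1|g_j|^2\operatorname{Im}(m_j+m_j^*)\,dx>0.$$
Hence $\operatorname{Im}z\theta'>0$ in every sector $S_k$.

### 3.3. Asymptotics

Let $\omega=e^{2\pi i/n}$ and $\Theta=\operatorname{diag}(\omega^b)_{b=0}^{n-1}$. We use Birkhoff's theorem in the following form [SS]. If $A\in L^1(0,1)$ has zero diagonal, then for large $|z|$ the system $u'=(z\Theta+A)u$ has a fundamental matrix $(I+o(1))e^{xz\Theta}$, uniformly in $x\in[0,1]$ and $\arg z$. The remainder is controlled by Riemann–Lebesgue integrals of $A$, so it is uniform for $A$ in compact sets.

**Lemma 8.** *For every $\epsilon>0$, as $|z|\to\infty$ through $\epsilon$-good radii,*
$$\frac{y_j(x,z)}{y_1(0,z)}=z^{j-1}e^{xz}(1+o(1)),\qquad \theta(z)=z+o(1),$$
*uniformly in $x\in[0,1]$, in $\arg z$, and for $v$ in compact sets.*

*Proof.* Write (1) for $u_j=z^{-j}y_j$ in the basis $e_b=(\omega^{bj})_j$. It takes the form above because $\sum v_j=0$. Let $u^{(b)}=e^{xz\omega^b}(e_b+o(1))$ be the Birkhoff solutions. Write a Floquet solution as
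$$u=\sum_b d_bu^{(b)}/w_b,\qquad w_b=\max(|e^{z\omega^b}|,|\rho|),\qquad \max_b|d_b|=d_{b_0}=1.$$
The equation $u(1)=\rho u(0)$ gives $d_b(e^{z\omega^b}-\rho)/w_b=o(1)$ for each $b$. So $\rho=e^{z\omega^{b_0}}(1+o(1))$.

For $b\ne b_0$, the number $z(\omega^b-\omega^{b_0})$ has modulus $2|z|\sin s_k$ for some $k$, so it stays away from $2\pi i\mathbb Z$. Hence $d_b=o(1)$. Since $|e^{xz\omega^b}|/w_b\le|\rho|^{x-1}$, we obtain
$$w_{b_0}u=e^{xz\omega^{b_0}}(e_{b_0}+o(1)).$$
By (6), this solution has label $z\omega^{b_0}$ and $\theta=z\omega^{b_0}+o(1)$. The solution with label $z$ therefore has $b_0=0$. ∎

### 3.4. The slits

By Puiseux's theorem, $\theta$ extends continuously to each closed sector.

Suppose that a boundary value $e^{\theta_\pm(z_0)}$ is not real. By continuity its label is $z_0$, so $z_0\notin\mathbb R$. This eigenvalue is simple, for otherwise two eigenvalues would share a label for nearby non-real $\lambda$. Hence $\theta$ is holomorphic near $z_0$, and $\operatorname{Im}z\theta'>0$ there by the minimum principle.

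It follows that $t$ on the real half-axes, and $t_+-t_-$ on each $\Lambda_k$, take values in $\pi\mathbb Z$. They are continuous, so they vanish by Lemma 8. Thus $t$ is continuous on $\overline{\mathbb C_+}$.

On each ray in $\mathbb C_+$ we have $t_X>0$ wherever $t\notin\pi\mathbb Z$. So $t$ is nondecreasing along the ray, from $0$ to $\infty$. Each set $\{z\in\Lambda_k:t=\pi l\}$ with $l\ge1$ is therefore a point or a segment. For $l=0$ it is empty or an attached segment. At a closed gap, $\theta$, $m_j$ and $m_j^*$ have removable singularities, and the strict inequalities persist. **Hence $\theta$ is a slit map.**

The $\epsilon$-good radii are $O(\epsilon)$-dense. So Lemma 8 and the monotonicity of $t$ give
$$t-\operatorname{Im}z\to0\quad\text{uniformly as }|z|\to\infty.\tag{9}$$
Thus $\gamma_{k,l}$ lies within $o(1)$ of $\pi le^{is_k}/\sin s_k$. For large $N$ the circles $|z|=R_N$ stay a fixed distance from the slits, and $\theta'\to1$ on them.

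Since $Y$ decreases in $s$, for $z\in\overline{S_k}$ the number $e^{Y(z)}$ is the $k$-th largest modulus of an eigenvalue of $M(z^n)$. So $\det(\rho-M)$ determines $\theta$, and $(c^{(k)})$ is the decreasing rearrangement of $c$.

**Stability of the gaps.** Let $v^\nu\to v$ weakly; the means may vary. Near every non-real Floquet solution, $\theta$ and the normalized Floquet solutions converge. Take two points of $\Lambda_k$ just outside $\gamma_a$, one on each side. For large $\nu$, the only slit or gap of $v^\nu$ between them is $\gamma_a^\nu$. Also $Y^\nu_\pm\to Y_\pm$ locally uniformly, by their description as ordered moduli. Hence the endpoints of $\gamma_a$ and the area $I_a$ are weakly continuous functions of $v$.

### 3.5. The divisor

The function $\rho=e^\theta$ is real and holomorphic on $\Gamma$. We first show that its eigenspace is one-dimensional at every point of $\partial\Omega$.

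* *Away from tips and corners*, the eigenvalue is simple, because $Y$ is strictly decreasing and $\delta>0$.
* *At a tip*, exactly two eigenvalues meet. Their discriminant changes sign, so it vanishes to an odd order $\alpha$, and $\delta\asymp|X-X_0|^{\alpha/2}$. Concavity of $\delta$ forces $\alpha=1$. So the corresponding $2\times2$ block of $M$ is not scalar.
* *At a corner*, suppose that the first component of a real Floquet solution has a zero. Then it has infinitely many, and by Rolle's theorem every component has a zero. Since $\lambda=0$, this forces $y_n=0,\dots,y_1=0$ in turn. So $y_1$ has no zeros, and the eigenspace is one-dimensional.

Near each boundary point, a column and a row of $\operatorname{adj}(\rho-M)$ therefore give real, holomorphic, nonzero choices of $y$ and $y^*$. The function $G$ is a nonvanishing multiple of $\partial_\rho\det(\rho-M)$. So its zeros on $\partial\Omega$, apart from corners, are the tips, and they are simple.

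Let $P\in\partial\Omega$ with $\lambda(P)\neq0$. As $z\to P$, the function $e^{-\int_0^xv_1}y_1(x,z)$ converges in $C^1$ to a real function, whose zeros are simple by Lemma 7. Its argument increases monotonically in $x$, by $t(z)$ per period. The increase is $\pi+o(1)$ near each zero and $o(1)$ elsewhere. Hence
$$y_1(\cdot,P)\text{ has exactly }t(P)/\pi\text{ zeros per period.}\tag{10}$$
In particular $y_1$ does not vanish on $O_0$. Applying this to $v^\dagger$, neither does $y_n^*$.

Fix $x$. The real meromorphic function $m_1(x,\cdot)$ has positive imaginary part in $\Omega$. It is therefore locally injective at boundary points, and it maps each oval onto $\mathbb R\cup\{\infty\}$ as a covering. So $y_1(x,\cdot)$ has a zero on each oval. The same holds for $y_n^*(x,\cdot)$.

Consider the real meromorphic function $E=y_1(x)y_n^*(x)/G$. By the stability of the gaps, its winding number along a small contour around $\gamma_a$ is constant under the homotopy $\kappa v$. For $v=0$ we have $E=z^{1-n}/n$, so the winding number is zero.

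At a closed gap, this shows that $E$ is regular and nonzero. For an open gap, apply the argument principle on $\Gamma$ between the contour and its mirror image. It shows that $y_1y_n^*$ has as many zeros on $O_a$ as $G$, namely two. So each of $y_1$ and $y_n^*$ has exactly one zero there, and it is simple. **This proves Theorem 1.**

We record three consequences.

**(A)** The function $m_1(x,\cdot)$ has one simple pole and one simple zero on each oval. It is finite and strictly monotone on $O_0$. It vanishes at $Q_1$, where $y=(e^{\int v_1},0,\dots,0)$, and this zero is simple. It has no other zeros or poles.

**(B)** Let $D^*$ be the divisor of zeros of $y_n^*(0,\cdot)$. By (8),
$$\eta_v:=\frac{y_1(0)y_n^*(0)}{G}\,d\lambda=\frac{y_1(0)y_n^*(0)}{\int_0^1y_1y_n^*\,dx}\,d\theta.$$
This is a real holomorphic differential on $\Gamma$ with zero divisor $D+D^*$. At corners, use the second expression and Hopf's lemma for $t$. By Lemma 8 for $v$ and $v^\dagger$, we have $\eta_v/d\theta\to1$ at infinity.

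**(C)** Each $\beta_a$ is weakly continuous. We already know this for $I_a$. If the limiting gap is open, any limit of the points $P_a^\nu$ is a point of $O_a$ with $y_1(0)=0$, so it equals $P_a$.

## 4. Proof of the identity (2)

Let $r=R_N$. By Lemma 8, the real functions $\ell_j=\log(m_j(x,r)/r)$ tend to $0$ uniformly. Also $\sum\ell_j=0$. Put $w_j=e^{\ell_j}-1-\ell_j$, and let $S$ be the cyclic shift of indices. Then (1) gives
$$\ell'=(S-I)(v+r\ell+rw).$$
So $r\ell=K_r(v+rw)$, where $K_r$ annihilates the $e_0$-component and multiplies $e^{2\pi i\nu x}e_b$, for $b\ne0$, by
$$\frac{r(\omega^b-1)}{2\pi i\nu-r(\omega^b-1)}.$$
These multipliers are uniformly bounded and tend to $-1$. Since $\|w\|=o(\|\ell\|)$, we get $r\ell\to-v$ in $L^2$. By (6),
$$r(\theta(r)-r)=\frac{r^2}n\sum_j\int_0^1w_j\ \longrightarrow\ \frac{\|v\|^2}{2n}.$$

On the other hand, Cauchy's formula for $\theta-z$ in the plane, cut along the slits and their mirror images, gives
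$$r(\theta(r)-r)=\frac1\pi\sum_k\sin s_k\int_0^\infty\frac{r^2\,\delta(\varrho e^{is_k})}{|r-\varrho e^{is_k}|^2}\,d\varrho.$$
The kernel is at most $\sin^{-2}s_k$ and tends to $1$. Fatou's lemma, followed by dominated convergence, yields
$$\frac1\pi\sum_k\sin s_k\int_{\Lambda_k}\delta\,|dz|=\frac{\|v\|^2}{2n}.\tag{11}$$

The left side of (11) equals $\lim\frac1{2\pi i}\oint_{|z|=R_N}(\theta-z)\,dz$. Writing $\theta^2=z^2+2z(\theta-z)+(\theta-z)^2$, we obtain
$$\frac1{2\pi i}\oint_{|z|=R_N}\theta^2\,\frac{dz}z\ \longrightarrow\ \frac{\|v\|^2}n.$$
Now collapse the contour. A small circle around $0$ contributes $|c|^2/n$ in the limit. A slit with $t=\pi l$ and its mirror image together contribute
$$\frac1\pi\int\operatorname{Im}(\theta_-^2-\theta_+^2)\,dX=2l\int\delta\,dX.$$
This is $2lI_{k,l}/n$ for a free slit and $0$ for an attached one. Since $\|v-c\|^2=\|v\|^2-|c|^2$, the identity (2) follows. ∎

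## 5. Injectivity

**Lemma 9.** *Let $F$ be a real meromorphic function on $\Gamma$. Suppose that it has no poles off the ovals, has at most one pole (counted with multiplicity) on each oval, and tends to $1$ at infinity. Then $F\equiv1$.*

*Proof.* Otherwise $F$ takes a real value $\kappa\ne1$ on $O_0$. For large $N$, the function $F-\kappa$ has equally many zeros and poles in $|z|<R_N$. But every oval containing a pole also contains a zero, and there is a further zero on $O_0$. ∎

Let $v,\tilde v\in\mathcal V_c$ and $\beta(v)=\beta(\tilde v)$. By Proposition 6 they have the same $\theta$ and $\Gamma$, and hence the same divisor. For $x\in[0,1]$, Lemmas 8 and 9 apply to
$$F=\frac{\tilde y_1(x,\cdot)\,y_1(0,\cdot)}{\tilde y_1(0,\cdot)\,y_1(x,\cdot)}$$
and give $F=1$. So $\ker(L_v-\lambda)=\ker(L_{\tilde v}-\lambda)$ for non-real $\lambda$, and by continuity for $\lambda=0$.

By §3.5, the unit shift $\mathcal T$ on $\ker L_v$ has one-dimensional eigenspaces. An invariant subspace is therefore determined by the characteristic polynomial of $\mathcal T$ on it. The subspace $\ker\big((\partial-v_j)\cdots(\partial-v_1)\big)$ is invariant, with polynomial $\prod_{i\le j}(\rho-e^{c_i})$. So these subspaces are the same for $v$ and $\tilde v$. Induction on $j$ gives $v_j=\tilde v_j$. ∎

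## 6. Surjectivity

In this section slit domains have finitely many slits. We add the point $z=\infty$ to $\Gamma$. The result is a compact surface whose genus $g$ is the number of ovals.

**Lemma 10.** *Each such domain carries exactly one slit map. Its data $t_\gamma$, $I_\gamma$, $c^{(k)}$ depend continuously on the tips.*

*Proof.* The differential $d\theta$ must be holomorphic except at $\infty$, equal $(1+O(z^{-2}))dz$ there, and have zero periods over the ovals. The ovals form a system of $a$-cycles, so exactly one such differential exists. It is real by uniqueness, and it depends continuously on the branch points. Its primitive $\theta=z+O(1/z)$ satisfies conditions 1 and 3.

Let there be $\nu$ corners, and let $\kappa\in\mathbb R\setminus\{0\}$. The differential $d\theta-\kappa\,d\lambda/(n\lambda)$ has $2g+\nu$ zeros. Along $\partial\Omega$ it equals $d(Y-\kappa X)$, so it has at least two zeros on each oval. On $O_0$, the function $Y-\kappa X$ tends to $(\operatorname{sign}\kappa)\infty$ at every corner and at one of the two ends. This gives $\nu$ more zeros.

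So there are no zeros in $\Omega$. Thus $z\theta'$ omits $\mathbb R\setminus\{0\}$ there, and by openness it omits $\mathbb R$. Since $z\theta'\sim z$, condition 2 follows. ∎

The next lemma is Krichever's construction [Kr], with the reality conditions checked.

**Lemma 11.** *Let $\theta$ be a slit map with finitely many slits and all $t_\gamma\in\pi\mathbb N$. Let $c$ be a permutation of $(c^{(k)})$, and let $D$ consist of one point on each oval. Then some real-analytic $v\in\mathcal V_c$ has quasimomentum $\theta$ and divisor $D$.*

*Proof.* List the zeros of $\lambda$, with multiplicity, as $Q_1,\dots,Q_n$, in such a way that $\theta(Q_j)=c_j$. For $x\in\mathbb R$ and $1\le j\le n+1$, let $\mathcal L_j(x)$ be the space of meromorphic functions $y$ on $\Gamma\setminus\{\infty\}$ such that
$$(y)\ge Q_1+\dots+Q_{j-1}-D,\qquad z^{1-j}e^{-xz}y\ \text{ is holomorphic at }\infty.$$
This is the space of sections of a line bundle of degree $g$. It is nonzero by Riemann–Roch, and it is spanned by its real elements.

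A nonzero real element has even total order on each oval. As a section, it therefore has an odd number of zeros there. This accounts for all its $g$ zeros, so as a section it vanishes neither at $\infty$ nor at a corner. Hence $\mathcal L_j(x)$ is one-dimensional, and is spanned by
$$y_j(x,\cdot)=z^{j-1}e^{xz}\big(1+\xi_j(x)/z+\cdots\big).$$
The bundles depend analytically on $x$ and the dimension is constant, so $y_j$ is analytic in $x$.

The function $\rho=e^\theta=e^z(1+O(1/z))$ is holomorphic and zero-free on $\Gamma\setminus\{\infty\}$. One-dimensionality now gives
$$y_j'-y_{j+1}=(\xi_j-\xi_{j+1})y_j,\qquad y_{n+1}=\lambda y_1,\qquad y_j(x+1)=\rho y_j(x),\qquad y_1(0,\cdot)=1.$$
So the functions $v_j=\xi_j-\xi_{j+1}$ are real, analytic and periodic, and their sum is zero.

By (6), the quasimomentum of $v$ equals $\theta$ for large $z$, and hence everywhere. Since $m_j$ vanishes at $Q_j$, formula (6) also gives $\int v_j=c_j$. Finally, the poles of $m_1(0,\cdot)=y_2(0,\cdot)$ lie in $D$. By (A), the divisor of $v$ is $D$. ∎

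**Lemma 12.** *Given $c$, a finite set $A$ of indices, and numbers $I_a>0$ for $a\in A$, there is a slit map whose free slits have exactly the data $(k,\pi l,I_a)$, $a=(k,l)\in A$, and whose $(c^{(k)})$ is the decreasing rearrangement of $c$.*

*Proof.* Let $K$ be the set of $k$ at which this rearrangement strictly decreases. Consider slit domains with attached slits on $\Lambda_k$, $k\in K$, and with free slits indexed by $A$ and ordered on each ray by $l$. Their tips range over an open subset of $\mathbb R^{2|A|+|K|}$. Let $\Phi$ send such a domain to
$$\big((t_a)_{a\in A},\ (I_a)_{a\in A},\ (c^{(k)}-c^{(k+1)})_{k\in K}\big).$$
The map $\Phi$ is continuous by Lemma 10 and injective by Proposition 6. By invariance of domain it is open.

Let $\mathcal A\subset(0,\infty)^{A\sqcup K}$ be the set of pairs $(I,d)$ such that $((\pi l)_a,I,d)$ lies in the range of $\Phi$. Then $\mathcal A$ is open. It suffices to show that it is relatively closed and nonempty.

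*Closedness.* Let points of $\mathcal A$ converge to $(I,d)$ with positive entries. Realize them by potentials, using Lemma 11. By (2) these potentials are bounded in $L^2$. By (C), the quasimomentum of a weak limit has the data $(I,d)$.

*Nonemptiness.* Give all slits length $\epsilon$. Let the free slits have midpoints $z_a$ with $|\operatorname{Im}z_a-\pi l|\le1$. The function $f=\theta-z$ is bounded. By the open mapping theorem, every value of $\operatorname{Im}f$ is attained on the boundary: take the rightmost point of the image on the corresponding horizontal line.

On each of the $g+1$ boundary components, $\operatorname{Im}f$ oscillates by at most $\epsilon$. Its range is an interval containing $0$. Therefore $|t_a-\operatorname{Im}z_a|\le(g+1)\epsilon$. For small $\epsilon$, Brouwer's theorem gives midpoints for which $t_a=\pi l$ for all $a$. ∎

**Proof of Theorem 2.** Let $b\in\ell^2$. By Lemmas 11 and 12, each finite truncation of $b$ equals $\beta(v^\nu)$ for some $v^\nu\in\mathcal V_c$. By (2) the $v^\nu$ are bounded. By (C), any weak limit $v$ satisfies $\beta(v)=b$. Together with Section 5, this shows that $\beta$ is bijective.

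If $v^\nu\to v$, then $\beta(v^\nu)\to\beta(v)$ coordinatewise, and the norms converge by (2). So $\beta$ is continuous.

Conversely, let $\beta(v^\nu)\to\beta(v)$. The $v^\nu$ are bounded, and by (C) and injectivity their only weak limit is $v$. The norms converge by (2), so $v^\nu\to v$. ∎

Corollary 3 follows from Theorem 2, Proposition 6 and Lemma 11.

## 7. Proof of Theorem 4

By (7), the map $\iota:z\mapsto-z$ is an isomorphism from the surface of $v$ to that of $v^\dagger$. It takes $O_{k,l}$ to $O_{n-k,l}$ with reversed orientation. Moreover,
$$I_{n-k,l}(v^\dagger)=I_{k,l}(v),\qquad D(v^\dagger)=\iota D^*(v).$$
By injectivity, $v=v^\dagger$ holds if and only if the areas are symmetric and $D^*=\iota D$.

*Injectivity.* Let $v$ and $\tilde v$ be symmetric, with the same $\beta_{k,l}$ for $k\le n/2$. They have the same areas, so the same $\Gamma$. By (B), the function $\eta_{\tilde v}/\eta_v$ has divisor $\tilde D+\iota\tilde D-D-\iota D$. On every oval at least one zero cancels one pole. By Lemma 9 the function equals $1$. Hence $\tilde D=D$ on all ovals, and $\tilde v=v$.

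*Surjectivity.* Take finitely supported data and extend the areas symmetrically. The slit map given by Lemma 12 is odd, by Proposition 6. So $\iota$ acts on $\Gamma$, and $\iota^*d\theta=-d\theta$. The points $P_a$ are prescribed on the ovals with $k\le n/2$. Let $g'$ be the number of these ovals.

A nonzero real differential without poles on an oval has an even number of zeros there. Consequently, **a real holomorphic differential that vanishes somewhere on every oval is zero**, because otherwise it would have at least $2g>2g-2$ zeros.

Real holomorphic differentials are parametrized by their periods over the ovals. So those with $\iota^*\zeta=-\zeta$ form a space of dimension $g'$. By the statement in bold, evaluation at the $g'$ prescribed points is injective on this space, hence bijective. We can therefore choose $\zeta$ in it so that $\eta=d\theta+\zeta$ vanishes at the prescribed points.

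Since $\iota^*\eta=-\eta$, the differential $\eta$ vanishes on every oval. It has $2g$ zeros, so it has exactly two on each. At a fixed point of $\iota$ its order is even. Hence its zero divisor is $D+\iota D$ for some $D\in\prod O_a$ extending the prescribed points.

Let $v\in\mathcal V_c$ correspond to $D$ by Lemma 11. The difference $\eta_v-\eta$ has at most a simple pole at $\infty$ and no other pole, so it is holomorphic. It vanishes on $D$, so it is zero. Thus $D^*=\iota D$ and $v=v^\dagger$.

The passage to general data, and the continuity of the map and its inverse, follow as in the proof of Theorem 2. ∎

## 8. Proof of Theorem 5

### 8.1. The equations

By Corollary 3(b), $D$ is the divisor of an isospectral potential. By (A) and Lemma 8, its function $m_1(0,\cdot)$ has the properties required of $\mathfrak m_D$. If $\tilde{\mathfrak m}$ is another such function, Lemma 9 applies to $\tilde{\mathfrak m}/m_1$. This proves (a).

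The function $w(\tau,u)=e^{-\int_0^\tau v_1}y_1(\tau,u)$ is $C^1$, has a simple zero at $u=u(P_a(\tau))$, and satisfies $w_\tau=\mathfrak m_{D(\tau)}w$. The implicit function theorem gives (3). The residue is never zero, so the motion is monotone. By (10), the point $P_{k,l}$ passes each point of its oval $l$ times per period.

### 8.2. Uniqueness

Let $\tilde D(\tau)$ be a solution of (3) with $\tilde D(0)=D(0)$. By Corollary 3(b), it corresponds to a continuous path in the compact isospectral torus. Fix $\tau$ and put
$$f=\int_0^\tau\big(\mathfrak m_{\tilde D(\tau')}-\mathfrak m_{D(\tau')}\big)\,d\tau'.$$
By Lemma 8, $f=o(z)$ at infinity.

By (3), the polar part of $\mathfrak m_{\tilde D(\tau')}$ at $\tilde P_a$ is $\partial_{\tau'}\log\big(u-u(\tilde P_a(\tau'))\big)$, and likewise for $D$. Integrating over short intervals of $\tau'$ shows that $e^f$ is a real meromorphic function on $\Gamma$ with divisor $\tilde D(\tau)-D(\tau)$. In particular, $\operatorname{Im}f$ is bounded near each oval and oscillates by at most $\pi$ on it.

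We show that $f$ tends to a constant at infinity. That constant is real, so Lemma 9 then gives $\tilde D(\tau)=D(\tau)$.

Let $a$ now run over the distant free slits and their mirror images. Let $z_a$ be the midpoint of $\gamma_a$, $\varepsilon_a$ its length, and $B_a$ the unit disc about $z_a$. By (9), $\varepsilon_a\to0$, and we may assume that the centres are at least $3$ apart.

For $h$ holomorphic near $\overline{B_a}\setminus\gamma_a$, let $h_a$ be its principal part. It is holomorphic off $\gamma_a$ and vanishes at $\infty$, and $h-h_a$ is holomorphic in $B_a$. Suppose that $\operatorname{Im}h_a$ is bounded and has oscillation at most $W$ on $\gamma_a$. The maximum principle and the Borel–Carathéodory inequality then give, for $|z-z_a|\ge1$,
$$|h_a(z)|\le\frac{CW\varepsilon_a}{|z-z_a|},\qquad|h_a'(z)|\le\frac{CW\varepsilon_a}{|z-z_a|^2}.\tag{12}$$

*The lengths are square summable.* By (9), $\theta'=1+o(1)$ on $\partial B_a$. By Cauchy's formula, $(\theta-\theta_a)'=1+o(1)$ on $\gamma_a$. So in the coordinate $z=z_a+e^{is_k}u$,
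$$\operatorname{Im}\theta_a=\text{const}-u\sin s_k+o(\varepsilon_a)\quad\text{on }\gamma_a.$$
Apply (12) to the difference between $\theta_a$ and $-i\sin s_k\,\big(u-\sqrt{u^2-\varepsilon_a^2/4}\big)$, and compare the coefficients of $1/u$. This gives
$$\int_{\gamma_a}\delta\,|dz|=\Big(\frac\pi4\sin s_k+o(1)\Big)\varepsilon_a^2.$$
By (11), $\sum\varepsilon_a^2<\infty$.

*A bound for $f'$.* Put $d_a=\max_{\partial B_a}|f'|$. The circle $\partial B_a$ meets some circle $|z|=R_N$, and each $\operatorname{Im}\mathfrak m_D$ has constant sign near $\partial B_a$. Harnack's inequality therefore gives $d_a=O(|z_a|)$.

On $\gamma_a$ we have $|(f-f_a)'|\le2d_a$. So (12) holds for $f_a$ with $W=\pi+2\varepsilon_ad_a$. Since $f=o(z)$ at infinity, Cauchy's formula gives
$$f'=f_*'+\sum_af_a',$$
where $f_*=O(1/z)$ accounts for the finitely many omitted slits. Consequently
$$d_b\le C'+C\sum_a\frac{\varepsilon_a^2d_a}{(1+|z_a-z_b|)^2},$$
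with $C$ independent of the omitted set. Omit enough slits that $C\sum\varepsilon_a^2\le\frac12$.

For $0<\kappa\le1$, the number $K_\kappa=\sup_a d_a/(1+\kappa|z_a|)$ is finite. Since $1+\kappa|z_a|\le(1+\kappa|z_b|)(1+|z_a-z_b|)$, we get $K_\kappa\le C'+K_\kappa/2$. Letting $\kappa\to0$ shows that the $d_a$ are bounded.

*Conclusion.* Now $f=\text{const}+f_*+\sum f_a$, with $|f_a(z)|\le C''\varepsilon_a/|z-z_a|$. On the circles $|z|=R_N$, the sums $\sum_a|z-z_a|^{-2}$ are uniformly bounded. By Cauchy–Schwarz, $\sum f_a\to0$ at infinity. This proves (b).

### 8.3. The trace formulas

For smooth $v$, the classical form of Birkhoff's method applies [Na, Ch. II]. A periodic substitution $I+\sum_{i\le K}z^{-i}G_i(x)$ makes the system of §3.3 diagonal up to $O(z^{-K})$. The proof of Lemma 8 then goes through with the diagonal solutions in place of $e^{xz\omega^b}$ and with $O(z^{-K})$ in place of $o(1)$.

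So $\chi=y_1'/y_1=v_1+m_1$ has an asymptotic expansion $z+\sum_{i\ge0}\chi_i(x)z^{-i}$ at infinity. Its coefficients are determined by the Riccati equation
$$\chi^4+6\chi^2\chi'+4\chi\chi''+3\chi'^2+\chi'''+2p(\chi^2+\chi')+2p'\chi+q=z^4.$$
Comparing powers of $z$ gives $\chi_0=0$ and
$$\chi_1=-\frac p2,\qquad\chi_2=\frac{p'}4,\qquad\chi_3=\frac{p^2+p''-2q}8,\qquad\chi_4=-\frac14\Big(p^2+\frac54p''-\frac32q\Big)'.$$
Since $\theta=\int_0^1\chi\,dx$, this gives the stated expansion of $\theta$.

By (3), $\dot\mu_a=-\operatorname{Res}_{P_a}\chi\,d\lambda$ and $\dot\varkappa_a=-\operatorname{Res}_{P_a}\chi\,d\theta$. The residue theorem on the part of $\Gamma$ with $|z|<R_N$ gives
$$\sum\dot\mu_a=-\frac1{2\pi i}\oint\chi\,d\lambda\ \longrightarrow\ -4\chi_4(\tau),$$
$$\sum\dot\varkappa_a=-\frac1{2\pi i}\oint(\chi-\theta)\,d\theta\ \longrightarrow\ \frac{p(\tau)-p_0}2.$$
These are the formulas (4). ∎

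As a check, take $q=p''+p^2$, so that the operator is $(-\partial^2-p)^2$. The second formula becomes $\sum\dot\mu_a=-(\frac12p^2+\frac14p'')'$. This is the derivative of the Dikii–Gelfand formula in [BK2].

## References

[BK1] A. Badanin, E. Korotyaev, Spectral asymptotics for periodic fourth-order operators, *Int. Math. Res. Not.* (2005).

[BK2] A. Badanin, E. Korotyaev, Trace formulas for fourth order operators on unit interval, II, arXiv:1412.4951.

[BK3] A. Badanin, E. Korotyaev, Inverse problem for the L-operator in the Lax pair of the Boussinesq equation on the circle, arXiv:2408.01873.

[BK4] A. Badanin, E. Korotyaev, Inverse problem for 3-rd order operators under the 3-point Dirichlet conditions, arXiv:2408.01886.

[Bo] N. P. Bondarenko, Third-order inverse spectral problem with the three-point boundary conditions, arXiv:2606.18757.

[Co] W. A. Coppel, *Disconjugacy*, Lecture Notes in Math. 220, Springer, 1971.

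[Du] B. A. Dubrovin, Periodic problems for the Korteweg–de Vries equation in the class of finite band potentials, *Funct. Anal. Appl.* 9 (1975).

[Gu] C. E. Gutiérrez, *The Monge–Ampère Equation*, Birkhäuser, 2001.

[KLRR] R. Kenyon, W. Y. Lam, S. Ramassamy, M. Russkikh, Dimers and circle patterns, *Ann. Sci. Éc. Norm. Supér.* 55 (2022).

[KO] R. Kenyon, A. Okounkov, Planar dimers and Harnack curves, *Duke Math. J.* 131 (2006).

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, *Ann. of Math.* 163 (2006).

[Ko] E. Korotyaev, Inverse problem for periodic "weighted" operators, *J. Funct. Anal.* 170 (2000).

[Kr] I. M. Krichever, Integration of nonlinear equations by the methods of algebraic geometry, *Funct. Anal. Appl.* 11 (1977).

[Mc] H. P. McKean, Boussinesq's equation on the circle, *Comm. Pure Appl. Math.* 34 (1981).

[MO] V. A. Marchenko, I. V. Ostrovskii, A characterization of the spectrum of Hill's operator, *Mat. Sb.* 97 (1975).

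[MR] G. Mikhalkin, H. Rullgård, Amoebas of maximal area, *Int. Math. Res. Not.* (2001).

[MT] H. P. McKean, E. Trubowitz, Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points, *Comm. Pure Appl. Math.* 29 (1976).

[Na] M. A. Naimark, *Linear Differential Operators, Part I*, Ungar, 1967.

[P1] V. G. Papanicolaou, The periodic Euler–Bernoulli equation, *Trans. Amer. Math. Soc.* 355 (2003), 3727–3759.

[P2] V. G. Papanicolaou, The inverse periodic spectral theory of the Euler–Bernoulli equation, *Dyn. Partial Differ. Equ.* 2 (2005), 127–148.

[SS] A. M. Savchuk, A. A. Shkalikov, Asymptotic analysis of solutions of ordinary differential equations with distribution coefficients, *Sb. Math.* 211 (2020); arXiv:1704.02736.

[Tr] E. Trubowitz, The inverse problem for periodic potentials, *Comm. Pure Appl. Math.* 30 (1977).
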